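\documentclass[a4paper,10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[DIV=10]{typearea}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label={\textup{(\arabic*)}}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Catp}{\mathrm{Cat}^{\mathrm{perf}}_\infty}
\newcommand{\Mot}{\mathcal{M}_{\mathrm{loc}}}
\newcommand{\Spt}{\mathrm{Spt}}
\newcommand{\Cub}{\mathrm{Cub}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\sA}{\mathcal{A}}
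\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\ee}{\mathsf{e}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Bimod}{Bimod}
\DeclareMathOperator{\Calk}{Calk}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Every localizing invariant is motivic below $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

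\begin{abstract}
We show that the universal finitary localizing invariant is also the universal $\kappa$-finitary localizing invariant if and only if the regular cardinal $\kappa$ is smaller than $\aleph_\omega$. The case $\kappa=\aleph_1$ is due to Ramzi, Sosnilo and Winges, building on work of Efimov. More precisely, every localizing invariant, with no continuity assumption, inverts the motivic equivalences between stable $\infty$-categories of size less than $\aleph_\omega$. On the other hand, we construct a localizing invariant which does not invert an explicit motivic equivalence between stable $\infty$-categories of size $\aleph_\omega$. No hypothesis on cardinal arithmetic is used.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The functor
\[
\gamma:\Catp\to\Mot
\]
of Blumberg, Gepner and Tabuada \cite{BGT} is designed to classify the localizing invariants that commute with filtered colimits. This leaves out topological cyclic homology, as well as many invariants built from infinite products of categories. Ramzi, Sosnilo and Winges proved that $\gamma$ is a Dwyer--Kan localization \cite[Theorem~1.5]{RSW}. Combining this with a theorem of Efimov, they found that $\gamma$ is more universal than its definition suggests: it also classifies the localizing invariants that commute with $\aleph_1$-filtered colimits \cite[Theorem~1.8]{RSW}. Efimov has since extended this to motives over a rigid base \cite{EfiRig}. To our knowledge, nothing was known for larger cardinals, and no localizing invariant was known not to factor through $\gamma$. In this paper we determine exactly how far the universal property of $\Mot$ extends.

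We use the terminology of \cite{RSW}.

\begin{defn}
A {\bf Karoubi sequence} is a cofiber sequence $\sC\to\sD\to\sE$ in $\Catp$ whose first functor is fully faithful. Let $\sX$ be a locally small stable $\infty$-category. A functor $E:\Catp\to\sX$ is
\begin{enumerate}
\item a {\bf localizing invariant} if $E(0)\simeq0$ and $E$ takes Karoubi sequences to cofiber sequences;
\item {\bf $\kappa$-finitary}, for a regular cardinal $\kappa$, if it commutes with $\kappa$-filtered colimits.
\end{enumerate}
The functors inverted by $\gamma$ are the {\bf motivic equivalences}.
\end{defn}

\begin{thm}\label{thm:main}
The following are equivalent for an infinite regular cardinal $\kappa$.
\begin{enumerate}
\item We have $\kappa<\aleph_\omega$.
\item The functor $\gamma$ is the universal $\kappa$-finitary localizing invariant. That is, whenever $\sX$ is stable and has $\kappa$-filtered colimits, the functor
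\[
\gamma^*:\Fun^{\kappa\text{-}\mathrm{fin}}_{\mathrm{ex}}(\Mot,\sX)\to\Fun^{\mathrm{loc},\kappa\text{-}\mathrm{fin}}(\Catp,\sX)
\]
from exact $\kappa$-finitary functors to $\kappa$-finitary localizing invariants is an equivalence.
\item Every $\kappa$-finitary localizing invariant with values in spectra inverts all motivic equivalences.
\end{enumerate}
\end{thm}

Both directions come from statements in which continuity plays no role. Define the {\bf size} of $\sC\in\Catp$ as the least infinite cardinal which bounds the number of isomorphism classes of objects, and the cardinality of every group of morphisms, in the homotopy category of $\sC$.

\subsubsection{Categories of size less than $\aleph_\omega$}
The positive half of Theorem~\ref{thm:main} rests on the following result.

\begin{thm}\label{thm:positive}
Every localizing invariant inverts every motivic equivalence between categories of size less than $\aleph_\omega$.
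\end{thm}

The countable case is the one treated in \cite{RSW}, and it is the start of an induction. A category of size $\aleph_n$ is the colimit of a chain of smaller ones, but an arbitrary localizing invariant need not preserve this colimit. We show that the colimit can nevertheless be reached from direct sums of the terms of the chain by a number of steps that depends only on $n$. For this we pass from chains to forests, and approximate a forest by forests with shorter branches. The approximation is a version of Todorcevic's subadditive colorings \cite[Section~9.1]{Tod}; see also \cite{LR}. The outcome parallels the theorems of Goblot and Mitchell \cite{Gob,Mit}, by which a directed set has finite cohomological dimension precisely when its cofinality is less than $\aleph_\omega$.

\subsubsection{A localizing invariant which does not factor through motives}
For a set $\Lambda$ and a finite poset $Y$, put
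\[
\sA_\Lambda(Y):=\colim_{F\subset\Lambda\text{ finite}}\Fun(Y^F,\Spt^\omega),
\]
where the transition functors are given by precomposition with projections. The inclusion of the discrete poset $\partial\Delta^1=\{0,1\}$ into $\Delta^1=\{0<1\}$ induces a restriction functor
\[
r_\Lambda:\sA_\Lambda(\Delta^1)\to\sA_\Lambda(\partial\Delta^1).
\]
For finite $\Lambda$, this is a tensor power of the functor $\Fun(\Delta^1,\Spt^\omega)\to\Spt^\omega\times\Spt^\omega$ from the additivity theorem. Since $\gamma$ preserves filtered colimits, $r_\Lambda$ is a motivic equivalence for every $\Lambda$.

\begin{thm}\label{thm:negative}
The motivic equivalence $r_\Lambda$ is inverted by all localizing invariants if and only if $|\Lambda|<\aleph_\omega$.
\end{thm}

The invariant which detects the failure is built in three steps. In Section~\ref{sec:cubes} we show how a partially exact functor on cubical diagrams of categories gives an exact functor with values in pro-spectra. In Section~\ref{sec:traces} we construct such a partially exact functor from Tate constructions of cyclic traces. In Section~\ref{sec:example} we evaluate it on cubes of infinite powers of a single category. The cardinal $\aleph_\omega$ enters only in this last step, through Kuratowski's free set theorem \cite{Kur}. The idea of using that theorem to convert an obstruction for finite diagrams into an obstruction for one large object comes from universal algebra; see Gillibert and Wehrung \cite{GW}.

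Together, the two theorems have the following consequence.

\begin{cor}\label{cor:sums}
There is a sequence $\sZ_0,\sZ_1,\dots$ in $\Catp$ such that every localizing invariant vanishes on each $\sZ_n$, but some localizing invariant does not vanish on $\bigoplus_n\sZ_n$.
\end{cor}

\subsection{Notation}
\begin{itemize}
\item $\Catp$ is the $\infty$-category of small idempotent complete stable $\infty$-categories. Its coproducts are written $\bigoplus_i\sC_i$, and quotients are always idempotent completed. We write $\Spt$ for spectra, $\sph$ for the sphere, and $\map$ for mapping spectra.
\item A superscript $\kappa$ indicates the subcategory of $\kappa$-compact objects. For regular uncountable $\kappa$, an object of $\Catp$ is $\kappa$-compact if and only if its size is less than $\kappa$ \cite[Proposition~3.4]{RSW}. Categories of size $\aleph_0$ are called countable.
\item An exact functor $f:\sC\to\sD$ induces a functor $f_!:\Ind(\sC)\to\Ind(\sD)$ with colimit-preserving right adjoint $f^*$.
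\item For a Karoubi sequence $\sC\xrightarrow{i}\sD\xrightarrow{q}\sE$, the functors $i_!$ and $q^*$ are fully faithful. We put $\cc=i_!i^*$ and $\ee=q^*q_!$, so that $\cc\to\id\to\ee$ is a cofiber sequence and $\cc\ee\simeq0\simeq\ee\cc$. An object of $\Ind(\sD)$ is {\bf local} if it lies in the image of $q^*$, or equivalently if it is right orthogonal to $\sC$.
\end{itemize}

\section{Acyclic categories}

In this section we reduce Theorem~\ref{thm:positive} to a vanishing statement and settle its countable case in a uniform way.

\subsection{Recollections}
Write $\Calk(\sD)=\Ind(\sD)^{\aleph_1}/\sD$. We rely on the following results.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The functor $\gamma$ is a finitary localizing invariant and a Dwyer--Kan localization at the motivic equivalences. Fully faithful functors are stable under pushouts in $\Catp$, and every cofiber sequence in $\Mot$ is equivalent to the image of a Karoubi sequence \cite[Theorem~1.5 and Section~2]{RSW}.
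\item\label{R2} Let $\kappa$ be regular. A functor on $\Mot$ is $\kappa$-finitary if and only if its composite with $\gamma$ is. If $\kappa$ is uncountable, then $\gamma$ preserves $\kappa$-compact objects, and every motivic equivalence is a $\kappa$-filtered colimit of motivic equivalences between $\kappa$-compact objects \cite[Lemmas~5.4 and~5.5, Corollary~5.7]{RSW}.
\item\label{R3} (Efimov \cite[Introduction]{EfiRig}; compare \cite[Theorem~6.22]{RSW}.) If $\sC$ is countable and $\sD$ is arbitrary, then
\[
\Omega^2\K\big(\Fun_{\mathrm{ex}}(\sC,\Calk^2(\sD))\big)\simeq\map(\gamma\sC,\gamma\sD).
\]
\item\label{R4} For every $\sC$ there are a category $\sD$ (the twofold Grayson construction on $\sC$) and an exact functor $\eta_\sC:\sC\to\Calk^2(\sD)$ which, for every regular uncountable $\kappa$, is inverted by all $\kappa$-finitary localizing invariants with presentable target \cite[Corollary~6.18 and Remark~6.19]{RSW}.
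\item\label{R5} (Efimov; see \cite[Lemma~A.13]{RSW}.) Let $\sA$ be the union of thick subcategories $0=\sA_{\le-1}\subset\sA_{\le0}\subset\sA_{\le1}\subset\cdots$ whose inclusions into $\sA$ have right adjoints. Then $E(\sA)\simeq E(\bigoplus_k\sA_{\le k}/\sA_{\le k-1})$ for every localizing invariant $E$.
\end{enumerate}
We also use that Karoubi sequences are stable under filtered colimits, direct sums, tensoring with a fixed category, and products. The last case holds because mapping spectra in Verdier quotients are filtered colimits, and products distribute over filtered colimits.

\begin{lem}\label{lem:accessible}
Let $\kappa$ be regular and uncountable, and let $f$ be a functor between $\kappa$-compact objects of $\Catp$. If some localizing invariant does not invert $f$, then some $\kappa$-finitary localizing invariant with values in $\Spt$ does not invert $f$.
\end{lem}
\begin{proof}
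Suppose that $c=\cofib E(f)$ is nonzero. Then $\map(c,E(-))$ is a localizing invariant which does not invert $f$. Restrict it to the $\kappa$-compact objects and let $E'$ be the $\kappa$-finitary extension of this restriction. We have to check that $E'$ is localizing.

Given a Karoubi sequence $\sC\to\sD\to\sE$, write $\sD$ as a $\kappa$-filtered colimit of $\kappa$-compact objects $\sD_j$. The preimage $\sC_j\subset\sD_j$ of $\sC$ is a full subcategory, so it is $\kappa$-compact. The given sequence is the colimit of the Karoubi sequences $\sC_j\to\sD_j\to\sD_j/\sC_j$, and $E'$ takes each of these to a cofiber sequence.
\end{proof}

In particular, the functors $\eta_\sC$ of \ref{R4} are inverted by all localizing invariants.

\begin{defn}
A category $\sZ\in\Catp$ is {\bf motivically trivial} if $\gamma(\sZ)\simeq0$, and {\bf acyclic} if every localizing invariant vanishes on it. A family $(\sZ_i)_{i\in I}$ is {\bf uniformly acyclic} if $\bigoplus_i\sZ_i$ is acyclic.
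\end{defn}

Retracts of acyclic categories are acyclic, and if two terms of a Karoubi sequence are acyclic, so is the third. A category is acyclic if it is {\bf flasque}, meaning that it has an exact endofunctor $\sigma$ with $\sigma\simeq\id\oplus\sigma$.

\begin{lem}\label{lem:closure}
\leavevmode
\begin{enumerate}
\item If $(\sZ_i)_{i\in I}$ is uniformly acyclic and $u:J\to I$ is any map, then $(\sZ_{u(j)})_{j\in J}$ is uniformly acyclic.
\item Let $\sA$ be generated by thick subcategories $\sA_0,\sA_1,\dots$ which form a uniformly acyclic family. Suppose that $\map(\sA_j,\sA_k)=0$ for all $j<k$, or that this holds for all $j>k$. Then $\sA$ is acyclic.
\end{enumerate}
\end{lem}
\begin{proof}
If $E$ is a localizing invariant, so is $E(\bigoplus_J-)$. Hence $\bigoplus_J\bigoplus_i\sZ_i$ is acyclic, and it has $\bigoplus_j\sZ_{u(j)}$ as a retract. This proves (1).

In the first case of (2), let $\sA_{\le k}$ and $\sA_{>k}$ be generated by the $\sA_j$ with $j\le k$ and with $j>k$. They form a semiorthogonal decomposition of $\sA$, so the inclusion of $\sA_{\le k}$ has a right adjoint. Moreover $\sA_{\le k}/\sA_{\le k-1}\simeq\sA_k$, and \ref{R5} applies. The second case follows by passing to opposite categories, which preserves acyclicity.
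\end{proof}

The next proof is the argument of \cite[Section~6]{RSW}, applied to a direct sum.

\begin{prop}\label{prop:countable}
Every family of countable, motivically trivial categories is uniformly acyclic.
\end{prop}
\begin{proof}
Let $\sZ=\bigoplus_i\sZ_i$ be the sum of such a family, and consider $\eta_\sZ:\sZ\to\Calk^2(\sD)$. We have
\[
\Fun_{\mathrm{ex}}(\sZ,\Calk^2(\sD))\simeq\prod_i\Fun_{\mathrm{ex}}(\sZ_i,\Calk^2(\sD)).
\]
Each factor has trivial K-theory by \ref{R3}, and K-theory commutes with products \cite[Theorem~1.3]{KW}. So the class of $\eta_\sZ$ in $\K_0$ of the left hand side is zero. By additivity, $E(\eta_\sZ)$ is null for every localizing invariant $E$. It is also an equivalence, and therefore $E(\sZ)\simeq0$.
\end{proof}

The usual categorical cones have at least the size of the continuum, which may exceed $\aleph_\omega$. We therefore need a smaller model.

\begin{lem}\label{lem:cone}
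There is a colimit-preserving functor $\cone:\Fun(\Delta^1,\Catp)\to\Catp$ such that $E(\cone(f))\simeq\cofib E(f)$ for every localizing invariant $E$. If the source and target of $f$ have size at most $\lambda$, then so does $\cone(f)$.
\end{lem}
\begin{proof}
Write the flasque category $\Spt^{\aleph_1}$ as an $\aleph_1$-filtered colimit of countable categories $\sF_j$ under $\Spt^\omega$. For each $j$ there is a $j'\ge j$ such that $\gamma(\sF_j)\to\gamma(\sF_{j'})$ is null, because $\gamma(\sF_j)$ is $\aleph_1$-compact by \ref{R2}. Enlarging $j'$, we may also assume that the countable kernel of the split surjection $\pi_*\map_{\sF_j}(\sph,\sph)\to\pi_*\sph$ maps to zero in $\sF_{j'}$. Iterating $j\mapsto j'$ and taking the sequential colimit gives a countable, motivically trivial category $\sF$ for which $\Spt^\omega\to\sF$ is fully faithful. It is acyclic by Proposition~\ref{prop:countable}. Hence $\sF\otimes\sC$ is acyclic for every $\sC$.

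For $f:\sC\to\sD$, let $\cone(f)$ be the pushout of $\sD\leftarrow\sC\to\sF\otimes\sC$. The second functor is fully faithful, so by \ref{R1} every localizing invariant preserves this pushout. The estimate on the size holds because $\lambda^+$-compact objects are closed under tensor products and pushouts.
\end{proof}

\section{Oplax colimits}

Both halves of the paper use the following construction. Let $I$ be a poset and let $\sD:I\to\Catp$ be a diagram, all of whose transition functors we denote by $g$. Let $\int\sD\to I$ be the associated cocartesian fibration. The {\bf oplax colimit} $L_I(\sD)\in\Catp$ is the universal target of a functor from $\int\sD$ which is exact on each fiber. We write $y_t:\sD_t\to L_I(\sD)$ for the restriction of the universal functor to the fiber over $t$.

The category $\Ind(L_I(\sD))$ consists of the functors $F:(\int\sD)^\op\to\Spt$ that are exact on each fiber. Such an $F$ has components $F_t\in\Ind(\sD_t)$. The functor $y_t$ is given by left Kan extension from the fiber, so that
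\begin{equation}\label{eq:oplax}\tag{$*$}
\map(y_t(x),F)\simeq\map(x,F_t),\qquad
y_t(x)_s\simeq\begin{cases}g^*x&\text{if }s\le t,\\0&\text{otherwise.}\end{cases}
\end{equation}
In particular, the $y_t$ are fully faithful and their images generate $L_I(\sD)$.

\begin{lem}\label{lem:oplax}
\leavevmode
\begin{enumerate}
\item If $J\subset I$ is downward closed, then $f:L_J(\sD)\to L_I(\sD)$ is fully faithful. The functor $f_!$ is extension by zero and $f^*$ is restriction.
\item The functor $\pi:L_I(\sD)\to\colim_I\sD$ is the quotient by the thick subcategory generated by the cofibers of the maps $y_s(x)\to y_t(gx)$ for $s\le t$. If $I$ has a greatest element $t$, then $y_t$ is right adjoint to $\pi$.
\item The functor $L_I$ takes pointwise Karoubi sequences to Karoubi sequences. An object $F$ is local for the resulting sequence if and only if all $F_t$ are local.
\end{enumerate}
\end{lem}
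\begin{proof}
For (1), use the pointwise formula for left Kan extensions. For (2), recall that functors out of $\colim_I\sD$ are functors out of $\int\sD$ which invert the cocartesian edges \cite[Corollary~3.3.4.3]{HTT}. The adjunction can be read off from \eqref{eq:oplax}.

By the description of $\int\sD$ as a weighted colimit \cite{GHN}, the functor $L_I$ is left adjoint to $\sE\mapsto(\Fun(I_{\ge s},\sE))_{s\in I}$. So it preserves cofibers. By \eqref{eq:oplax} it preserves fully faithful functors, and the local objects are as stated in (3).
\end{proof}

\section{Colimits over forests}

In this section we prove Theorem~\ref{thm:positive}.

\begin{defn}
Let $\lambda$ be an infinite cardinal. A {\bf $\lambda$-forest} is a poset in which the set of predecessors of each element is well-ordered and has cardinality less than $\lambda$.
\end{defn}

The ordinal $\omega_n$ is an $\aleph_n$-forest. There is no bound on the cardinality of a $\lambda$-forest, and a disjoint union of $\lambda$-forests is a $\lambda$-forest.

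\begin{lem}\label{lem:forest}
Let $\lambda$ be regular and let $(T,<)$ be a $\lambda^+$-forest. Then $<$ is the union of an increasing family of orders $(<_\xi)_{\xi<\lambda}$, each of which makes $T$ a $\lambda$-forest.
\end{lem}
\begin{proof}
Let $P(t)$ be the set of predecessors of $t$. We construct subsets $P_\xi(t)\subset P(t)$ of cardinality less than $\lambda$, increasing in $\xi$ and with union $P(t)$, such that
\begin{equation}\label{eq:coherent}
P_\xi(s)=P_\xi(t)\cap P(s)\quad\text{for all }s\in P_\xi(t).
\end{equation}
Declaring $s<_\xi t$ if $s\in P_\xi(t)$ then gives the required orders.

We argue by well-founded recursion on $t$, and may assume that $P(t)$ is nonempty. Enumerate $P(t)=\{s_\eta\mid\eta<\lambda\}$, allowing repetitions. Any two elements of $P(t)$ are $<_\xi$-comparable for all large $\xi$. Since $\lambda$ is regular, for each $\eta$ we can choose $\xi_\eta$ with $\eta\le\xi_\eta<\lambda$ such that $\{s_{\eta'}\mid\eta'\le\eta\}$ is a chain for $<_{\xi_\eta}$. Then $G_\xi=\{s_\eta\mid\xi_\eta\le\xi\}$ is a $<_\xi$-chain of cardinality less than $\lambda$. Put
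\[
P_\xi(t)=\bigcup_{u\in G_\xi}\big(\{u\}\cup P_\xi(u)\big).
\]
These sets increase with $\xi$, exhaust $P(t)$, and have cardinality less than $\lambda$. Any two elements of $P_\xi(t)$ lie in a single set $\{u\}\cup P_\xi(u)$ with $u\in G_\xi$. So \eqref{eq:coherent} for $t$ follows from \eqref{eq:coherent} for the elements $u$.
\end{proof}

\begin{prop}\label{prop:colimits}
Let $n$ be a natural number and let $\sZ:T\to\Catp$ be a diagram whose values form a uniformly acyclic family. Then $\colim_T\sZ$ is acyclic in each of the following cases.
\begin{enumerate}
\item[$(\mathrm F_n)$] $T$ is an $\aleph_n$-forest and all transition functors are fully faithful.
\item[$(\mathrm C_n)$] $T=\omega_n$ and the transition functors are arbitrary.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Proof of $(\mathrm F_0)$.} The height of $t\in T$ is its number of predecessors, which is finite. If it is positive, let $t^-$ be the immediate predecessor of $t$. By \eqref{eq:oplax}, the categories $y_t(\sZ_t)$ with $t$ of height $k$ are mutually orthogonal, so they generate a copy $\sA_k\subset L_T(\sZ)$ of their direct sum. Moreover $\map(\sA_j,\sA_k)=0$ for $j>k$. Thus $L_T(\sZ)$ is acyclic by Lemma~\ref{lem:closure}.

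By Lemma~\ref{lem:oplax}, the kernel of $L_T(\sZ)\to\colim_T\sZ$ is generated by the objects
\[
c_t(x)=\cofib\big(y_{t^-}(x)\to y_t(gx)\big),\qquad x\in\sZ_{t^-}.
\]
Since $g$ is fully faithful, \eqref{eq:oplax} shows that $c_t(x)$ has component $gx$ at $t$ and that its other components vanish. Applying \eqref{eq:oplax} again, we see that $c_t:\sZ_{t^-}\to L_T(\sZ)$ is fully faithful, and that $\map(c_t(x),c_s(x'))=0$ unless $s=t$ or $s=t^-$. We group the categories $c_t(\sZ_{t^-})$ by the height of $t$. The family $(\sZ_{t^-})_t$ is uniformly acyclic by Lemma~\ref{lem:closure}(1), so the kernel is acyclic by Lemma~\ref{lem:closure}(2). Hence $\colim_T\sZ$ is acyclic.

\emph{$(\mathrm F_n)$ implies $(\mathrm C_n)$.} For $\alpha<\omega_n$, consider $\pi:L_{[0,\alpha]}(\sZ)\to\sZ_\alpha$. Let $\sZ'_\alpha$ be the category of $\aleph_1$-compact objects $F\in\Ind(L_{[0,\alpha]}(\sZ))$ for which $\pi_!F$ is compact. The functor $\pi_!:\sZ'_\alpha\to\sZ_\alpha$ has the fully faithful right adjoint $y_\alpha$. Denoting its kernel by $\sY_\alpha$, we get Karoubi sequences
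\[
\sY_\alpha\to\sZ'_\alpha\to\sZ_\alpha
\]
which are natural in $\alpha$. By Lemma~\ref{lem:oplax}(1), the $\sY_\alpha$ and the $\sZ'_\alpha$ form increasing chains of full subcategories of $\Ind(L_{\omega_n}(\sZ))$.

Each $\sY_\alpha$ is closed under $F\mapsto\bigoplus_{\mathbf N}F$, so both $\bigoplus_\alpha\sY_\alpha$ and $\colim_\alpha\sY_\alpha$ are flasque. The first fact shows that $(\sZ'_\alpha)_\alpha$ is uniformly acyclic, and so $\colim_\alpha\sZ'_\alpha$ is acyclic by $(\mathrm F_n)$. The second fact now shows that $\colim_\alpha\sZ_\alpha$ is acyclic.

\emph{$(\mathrm F_n)$ and $(\mathrm C_n)$ imply $(\mathrm F_{n+1})$.} By Lemma~\ref{lem:forest}, an $\aleph_{n+1}$-forest $T$ is the filtered colimit of $\aleph_n$-forests $T_\xi=(T,<_\xi)$ with $\xi<\omega_n$. Therefore
\[
\colim_T\sZ\simeq\colim_{\xi<\omega_n}\ \colim_{T_\xi}\sZ.
\]
The direct sum of the inner colimits is the colimit of $\sZ$ over the $\aleph_n$-forest $\coprod_\xi T_\xi$. It is acyclic by Lemma~\ref{lem:closure}(1) and $(\mathrm F_n)$. So $(\mathrm C_n)$ applies to the outer colimit.
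\end{proof}

\begin{thm}\label{thm:uniform}
For every natural number $n$, every family of motivically trivial categories of size at most $\aleph_n$ is uniformly acyclic.
\end{thm}
\begin{proof}
We use induction on $n$. The case $n=0$ is Proposition~\ref{prop:countable}.

Let $n\ge1$ and let $\sZ$ be motivically trivial of size at most $\aleph_n$. Then $\sZ$ is a colimit of compact objects over a directed set of cardinality at most $\aleph_n$. Exhausting this set by a chain of smaller directed subsets, we obtain $\sZ\simeq\colim_{\alpha<\omega_n}\sZ_\alpha$ with all $\sZ_\alpha$ of size at most $\aleph_{n-1}$. By \ref{R2}, each $\gamma(\sZ_\alpha)$ is $\aleph_n$-compact, so $\gamma(\sZ_\alpha)\to\gamma(\sZ_\beta)$ is null for some $\beta>\alpha$. Consider the suprema $\delta$ of the sequences $\alpha_0<\alpha_1<\cdots$ for which all maps $\gamma(\sZ_{\alpha_k})\to\gamma(\sZ_{\alpha_{k+1}})$ are null. They form an unbounded subset of $\omega_n$. For each of them, $\colim_{\alpha<\delta}\sZ_\alpha$ is motivically trivial and of size at most $\aleph_{n-1}$. Replacing our chain by the chain of these colimits, we may assume that all $\sZ_\alpha$ are motivically trivial.

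Now let $(\sZ^i)_i$ be a family as in the statement, and choose such a chain $(\sZ^i_\alpha)_\alpha$ for each member. Then
\[
\bigoplus_i\sZ^i\simeq\colim_{\alpha<\omega_n}\ \bigoplus_i\sZ^i_\alpha .
\]
The category $\bigoplus_{\alpha,i}\sZ^i_\alpha$ is acyclic by the inductive hypothesis, and we conclude by $(\mathrm C_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Let $f$ be a motivic equivalence between categories of size at most $\aleph_n$. By Lemma~\ref{lem:cone}, $\cone(f)$ is motivically trivial of size at most $\aleph_n$. It is acyclic by Theorem~\ref{thm:uniform}, so every localizing invariant inverts $f$.
\end{proof}

\section{\texorpdfstring{Resolving cubes of stable $\infty$-categories}{Resolving cubes of stable infinity-categories}}\label{sec:cubes}

We now begin the construction of the counterexample. For $n\ge1$, let $\bn=\{0,\dots,n-1\}$ and let $\sP(\bn)$ be its poset of subsets.

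\begin{defn}
A {\bf cube} $D$ is a sequence of functors $\sP(\bn)\to\Catp$, $S\mapsto D_S$, one for each $n\ge1$. Cubes form an $\infty$-category $\Cub$, in which we define Karoubi sequences pointwise. A Karoubi sequence of cubes $C\to D\to E$ is {\bf adjointable} if $f_!$ preserves local objects for every transition functor $f$ of $D$.
\end{defn}

No relation between different values of $n$ is required. Constructions with cubes are carried out for each $n$ separately, and we omit $n$ from the notation.

For a cube $D$, define cubes $TD$ and $ND$ by
\[
(TD)_S=L_{\sP(S)}(D),\qquad (ND)_S=\ker\big(\pi:(TD)_S\to D_S\big).
\]
By Lemma~\ref{lem:oplax}(2), we have a natural Karoubi sequence $ND\to TD\to D$.

\begin{lem}\label{lem:TN}
If $\Xi$ is a Karoubi sequence of cubes, then so are $T\Xi$ and $N\Xi$, and $T\Xi$ is adjointable.
\end{lem}
\begin{proof}
The claims about $T\Xi$ follow from parts (1) and (3) of Lemma~\ref{lem:oplax}, since extension by zero preserves the property that all components are local.

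Each of the subcategories $(ND)_S$ and $L_{\sP(S)\setminus\{S\}}(D)$ forms a semiorthogonal decomposition of $(TD)_S$ together with $y_S(D_S)$. So both map by equivalences to $(TD)_S/y_S(D_S)$. For fixed $S$, this identifies $(ND)_S$ with an oplax colimit, naturally in $D$, and Lemma~\ref{lem:oplax}(3) applies again.
\end{proof}

\subsection{The tower of a functor}
Let $\Phi:\Cub\to\Spt$ be a functor with $\Phi(0)\simeq0$. Its {\bf defect} on a Karoubi sequence $\Xi=(C\to D\to E)$ is
\[
\delta\Phi(\Xi)=\cofib\big(\Phi(D)/\Phi(C)\to\Phi(E)\big).
\]
We say that $\Phi$ is {\bf exact on $\Xi$} if the defect vanishes.

For a functor $G$ with a natural transformation $G\to\Phi$, put
\[
G'(D)=\cofib\big(G(ND)\to\Phi(ND)\to\Phi(TD)\big).
\]
Since $ND\to TD\to D$ is zero, $G'$ again maps to $\Phi$. Thus $G\mapsto G'$ is an endofunctor of the $\infty$-category of functors over $\Phi$. Set $\Phi_0=\Phi$ and $\Phi_{m+1}=\Phi_m'$. Applying the endofunctor repeatedly to $\Phi_1\to\Phi_0$ gives a tower
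\[
\cdots\to\Phi_2\to\Phi_1\to\Phi_0=\Phi,
\]
which we regard as a functor $\Phi_\infty$ from $\Cub$ to the stable $\infty$-category $\Pro(\Spt)$.

\begin{prop}\label{prop:tower}
If $\Phi$ is exact on all adjointable Karoubi sequences, then $\Phi_\infty$ takes all Karoubi sequences to cofiber sequences.
\end{prop}
\begin{proof}
It suffices to show that $\delta\Phi_{m+1}(\Xi)\to\delta\Phi_m(\Xi)$ is null for all $m$ and all $\Xi=(C\to D\to E)$. By Lemma~\ref{lem:TN} we have $\delta\Phi(T\Xi)\simeq0$, and hence $\delta\Phi_{m+1}(\Xi)\simeq\Sigma\,\delta\Phi_m(N\Xi)$, compatibly with the maps of the tower. So we may assume that $m=0$.

Let $P=TD/NC$. Since $TC/NC\simeq C$ and $TD/TC\simeq TE$, we have a Karoubi sequence
\[
\Xi'=(C\to P\to TE).
\]
The embedding $\Ind(P_S)\subset\Ind((TD)_S)$ identifies the local objects for $\Xi'$ with those for $T\Xi$. The transition functors of $\Ind(P)$ are those of $\Ind(TD)$ followed by localization. Since $T\Xi$ is adjointable, so is $\Xi'$.

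The functor $TD\to D$ kills $NC$ and induces a map $\Xi'\to\Xi$. The functor $NE\simeq ND/NC\to P$ induces a map from $\Xi''=(0\to NE\to NE)$ to $\Xi'$, and the composite $\Xi''\to\Xi$ is zero. On third terms, $\Xi''\to\Xi'\to\Xi$ is the sequence $NE\to TE\to E$. It follows that the composite
\[
\theta_\Xi:\Phi_1(E)=\Phi(TE)/\Phi(NE)\to\Phi(E)\to\delta\Phi(\Xi)
\]
factors through $\delta\Phi(\Xi')/\delta\Phi(\Xi'')\simeq0$. All of this is natural in $\Xi$, so the natural transformation $\theta$ is null.

Now evaluate $\theta$ on the square of Karoubi sequences
\[
\begin{tikzcd}
(0\to C\to C)\ar[r]\ar[d]&(0\to D\to D)\ar[d]\\
(C\to C\to0)\ar[r]&(C\to D\to E)
\end{tikzcd}
\]
and take total cofibers. This gives a null composite $\delta\Phi_1(\Xi)\to\delta\Phi(\Xi)\to Q$, where $Q$ is the total cofiber of $\delta\Phi$ on the square. The square of first terms and the square of second terms each have two parallel identity maps, so $\Phi$ has vanishing total cofiber on both. Hence $\delta\Phi(\Xi)\to Q$ is an equivalence, and $\delta\Phi_1(\Xi)\to\delta\Phi(\Xi)$ is null.
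\end{proof}

To compute the tower, we keep track of how the Beck--Chevalley condition deteriorates under $N$. Let $D$ be a cube with transition functors $g$, and let $S,S'\subset\bn$. There is a Beck--Chevalley transformation $g_!g^*\to g^*g_!$ of functors $\Ind(D_{S'})\to\Ind(D_S)$, whose source passes through $S\cap S'$ and whose target passes through $S\cup S'$. Denote its cofiber by $\beta^D(S,S')$.

\begin{defn}
A sequence $(S_0,\dots,S_k)$ of subsets of $\bn$ is {\bf convex} if for every $a\in\bn$ the set $\{j\mid a\notin S_j\}$ is an interval, possibly empty. A cube $D$ has {\bf level $\le l$} if
\[
\beta^D(S_0,S_1)\circ\beta^D(S_1,S_2)\circ\dots\circ\beta^D(S_l,S_{l+1})\simeq0
\]
for all $n$ and all convex sequences $(S_0,\dots,S_{l+1})$.
\end{defn}

Thus level $0$ means that all Beck--Chevalley transformations are equivalences. By Lemma~\ref{lem:oplax}(1), every cube of the form $TD$ has level $0$.

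\begin{lem}\label{lem:mates}
Let $C\xrightarrow{i}P\xrightarrow{q}D$ be a Karoubi sequence of cubes in which $P$ has level $0$. Denote the transition functors of $P$ by $f$. For all $S,S'\subset\bn$ we have
\[
\Sigma^{-1}\beta^D(S,S')\simeq q_!f^*\,\cc_{S\cup S'}\,f_!q^*,\qquad
\beta^C(S,S')\simeq i^*f_!\,\ee_{S\cap S'}\,f^*i_!,
\]
where the subscripts indicate the vertex at which $\cc$ and $\ee$ are applied.
\end{lem}
\begin{proof}
Let $h$ and $g$ be the transition functors of $C$ and $D$. Since mates are compatible with the pasting of squares, we have commutative diagrams
\[
\begin{tikzcd}[column sep=small]
q_!f_!f^*\ar[r]\ar[d,"\simeq"']&q_!f^*f_!\ar[r]&g^*q_!f_!\ar[d,"\simeq"]\\
g_!q_!f^*\ar[r]&g_!g^*q_!\ar[r]&g^*g_!q_!
\end{tikzcd}
\qquad
\begin{tikzcd}[column sep=small]
i_!h_!h^*\ar[r]\ar[d,"\simeq"']&i_!h^*h_!\ar[r]&f^*i_!h_!\ar[d,"\simeq"]\\
f_!i_!h^*\ar[r]&f_!f^*i_!\ar[r]&f^*f_!i_!.
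\end{tikzcd}
\]
Using $f^*q^*\simeq q^*g^*$, the mate $q_!f^*\to g^*q_!$ is identified with the unit $q_!f^*\to q_!f^*\ee$. So after precomposing the first diagram with $q^*$, both of its left horizontal arrows are equivalences. This identifies the Beck--Chevalley transformation of $D$ with $q_!f^*f_!q^*\to q_!f^*\ee f_!q^*$, and the first formula follows by taking fibers.

Similarly, the mate $i_!h^*\to f^*i_!$ is the counit $\cc f^*i_!\to f^*i_!$. After postcomposing the second diagram with $i^*$, both of its right horizontal arrows are equivalences. This identifies the Beck--Chevalley transformation of $C$ with $i^*f_!\cc f^*i_!\to i^*f_!f^*i_!$, and the second formula follows by taking cofibers.
\end{proof}

Given any Karoubi sequence of cubes and $S\subset\bn$, let $f$ be the transition functor of the middle term from $S$ to $\bn$, and put
\[
\Delta_S=\cc_\bn\,f_!\,\ee_S\,f^*.
\]
This functor vanishes if the sequence is adjointable.

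\begin{prop}\label{prop:level}
Let $D$ be a cube of level $\le l$.
\begin{enumerate}
\item The cube $ND$ has level $\le l+1$.
\item Let $p\ge l+2$ and let $S_1,\dots,S_p\subset\bn$ have pairwise disjoint complements. Then $\Delta_{S_1}\circ\dots\circ\Delta_{S_p}\simeq0$ for the sequence $ND\to TD\to D$.
\end{enumerate}
\end{prop}
\begin{proof}
We apply Lemma~\ref{lem:mates} to $ND\xrightarrow{i}TD\xrightarrow{q}D$.

For (1), let $(S_0,\dots,S_{l+2})$ be convex and put $R_j=S_j\cap S_{j+1}$. Then $(R_0,\dots,R_{l+1})$ is convex. Convexity also gives $S_j\subset S_{j-1}\cup S_{j+1}$, and so $R_{j-1}\cup R_j=S_j$ for $1\le j\le l+1$. By the second formula of the lemma, $\beta^{ND}(S_j,S_{j+1})$ is the composite $(i^*f_!q^*)(q_!f^*i_!)$, which passes through $\Ind(D_{R_j})$. Composing these $l+2$ functors and regrouping, we obtain
\[
(i^*f_!q^*)\circ(q_!f^*\cc_{S_1}f_!q^*)\circ\dots\circ(q_!f^*\cc_{S_{l+1}}f_!q^*)\circ(q_!f^*i_!).
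\]
By the first formula, the $l+1$ inner factors are the functors $\Sigma^{-1}\beta^D(R_{j-1},R_j)$. Their composite is zero.

For (2), write $\ee=q^*q_!$ and regroup in the same way. Since $S_t\cup S_{t+1}=\bn$, the composite $\Delta_{S_1}\circ\dots\circ\Delta_{S_p}$ contains the $p-1\ge l+1$ consecutive factors $q_!f^*\cc_\bn f_!q^*\simeq\Sigma^{-1}\beta^D(S_t,S_{t+1})$. The sequence $(S_1,\dots,S_p)$ is convex, so their composite is zero.
\end{proof}

\section{Tate constructions of cyclic traces}\label{sec:traces}

Fix a prime $p$. In this section we construct a functor $\Phi^p:\Cub\to\Spt$ which is exact on a Karoubi sequence as soon as the composites in Proposition~\ref{prop:level}(2) vanish.

\subsection{Bimodules}
For $\sA\in\Catp$, let $\Bimod(\sA)$ be the $\infty$-category of colimit-preserving endofunctors of $\Ind(\sA)$. We identify such an endofunctor $M$ with the biexact functor $M(x,y)=\map(x,My)$ on $\sA^\op\times\sA$. Composition and trace are given by coends, that is, by colimits over the twisted arrow category $\Tw(\sA)$:
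\[
(MM')(x,y)\simeq\int^{z}M(x,z)\otimes M'(z,y),\qquad \tr(M)=\int^xM(x,x).
\]
The first formula comes from the co-Yoneda lemma, together with the presentation of $\map(x,-)$ as $\colim_k\Sigma^{-k}\Sigma^\infty\mathrm{Map}(\Sigma^{-k}x,-)$. The second defines topological Hochschild homology with coefficients in $M$; compare \cite{HNS}. In particular $\tr(\id)\simeq\THH(\sA)$. By the Fubini theorem for coends we have $\tr(MM')\simeq\tr(M'M)$, also when $M$ and $M'$ go back and forth between two different categories.

By a {\bf pair} $(\sA,M)$ we mean a category $\sA\in\Catp$ with a diagram $M:\sP(\bn)\to\Bimod(\sA)$. A map of pairs $(\sA,M)\to(\sA',M')$ consists of an exact functor $u$ and a natural transformation $M_S(x,y)\to M'_S(ux,uy)$. For each $n$, a cube $D$ functorially determines a pair $(D_\bn,M^D)$, where
\[
M^D_S=f_!f^*,\qquad M^D_S(x,y)\simeq\int^{z\in D_S}\map(x,fz)\otimes\map(fz,y)
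\]
for the transition functor $f:D_S\to D_\bn$.

\subsection{\texorpdfstring{Construction of $\Phi^p$}{Construction of Phi}}
Identify the cyclic group $C_p$ with $\mathbf Z/p$. Let $\overline X$ be the poset of tuples $\mathbf S=(S_t)_{t\in C_p}$ of subsets of $\bn$ with pairwise disjoint complements, ordered by inclusion. It has the greatest element $\top=(\bn,\dots,\bn)$, and we put $X=\overline X\setminus\{\top\}$. An element of $X$ amounts to a nonempty partial function from $\bn$ to $C_p$. So the realization of $X$ is the $n$-fold join of $C_p$, which is $(n-2)$-connected.

For a pair $(\sA,M)$ and $\mathbf S\in\overline X$, put
\[
\Theta_{\mathbf S}(\sA,M)=\int^{(x_t)\in\prod_{C_p}\sA}\ \bigotimes_{t\in C_p}M_{S_t}(x_t,x_{t+1})\ \simeq\ \tr(M_{S_1}\circ\dots\circ M_{S_p}),
\]
and define
\[
\Psi(\sA,M)=\Fp\otimes\colim_{\mathbf S\in X}\Theta_{\mathbf S}(\sA,M)\ \in\ \Mod(\Fp)^{BC_p}.
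\]
The action of $C_p$ arises as follows. The group acts on $\overline X\times\prod_{C_p}\Tw(\sA)$ by translating indices. The family of tensor factors is an equivariant functor from this category to $\prod_{C_p}\Spt$, namely the one coinduced from the factor with $t=0$. The tensor product $\prod_{C_p}\Spt\to\Spt$ is $C_p$-invariant. So the colimit inherits an action, functorially in the pair.

For a cube $D$, we abbreviate $\Psi(D_\bn,M^D)$ to $\Psi(D)$, and similarly for $\Theta_{\mathbf S}$. The formulas show that $\Psi$ preserves filtered colimits of cubes.

It remains to combine the different values of $n$. For a sequence $V=(V_n)_{n\ge1}$ in $\Mod(\Fp)^{BC_p}$, put
\[
\tau(V)=\Big(\prod_nV_n\Big/\bigoplus_nV_n\Big)^{tC_p}.
\]
The functor $\tau$ is exact. It vanishes if all $V_n$ are induced from the trivial group, because sums and products of induced objects are induced. It also vanishes if the connectivity of $V_n$ tends to infinity, because then the sum and the product agree. On the constant sequence $\Fp$ with trivial action it is nonzero. We define
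\[
\Phi^p(D)=\tau\Psi(D).
\]

The next lemma is the usual argument for the exactness of Tate powers \cite[Proposition~III.1.1]{NS}; for traces of bimodules, see also \cite{KMN}.

\begin{lem}\label{lem:tate}
Fix a category $\sA$ for each $n$. Then $\tau\Psi(\sA,M)$ is an exact functor of the sequence of diagrams $M$.
\end{lem}
\begin{proof}
Allowing a different diagram in each tensor factor exhibits $\Psi(\sA,-)$ as the diagonal of a $C_p$-invariant functor $\Psi^{(p)}$ of $p$ variables, which is exact in each of them. Let $M'\to M\to M''$ be a cofiber sequence. The two-step filtration of $M$ induces an equivariant filtration of $\Psi(\sA,M)$ with graded pieces indexed by $0\le j\le p$. The $j$-th piece is the sum, over the subsets $R\subset C_p$ of cardinality $j$, of the value of $\Psi^{(p)}$ with $M''$ in the places $t\in R$ and $M'$ in the others. The extreme pieces are $\Psi(\sA,M')$ and $\Psi(\sA,M'')$. The others are induced, since $C_p$ acts freely on its nonempty proper subsets. So $\tau$ kills them.
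\end{proof}

\begin{prop}\label{prop:defect}
Let $\Xi$ be a Karoubi sequence of cubes such that $\Delta_{S_1}\circ\dots\circ\Delta_{S_p}\simeq0$ for all $n$ and all $\mathbf S\in X$. Then $\Phi^p$ is exact on $\Xi$. In particular, $\Phi^p$ is exact on adjointable sequences.
\end{prop}
\begin{proof}
Write $\Xi=(C\xrightarrow{i}D\xrightarrow{q}E)$, and let $M=M^D$, $\cc=\cc_\bn$ and $\ee=\ee_\bn$. Consider the diagrams of $D_\bn$-bimodules
\[
M'_S=i_!M^C_Si^*\simeq f_!\cc_Sf^*,\qquad M''_S=q^*M^E_Sq_!\simeq\ee M_S\ee .
\]
The maps of pairs induced by $i$ and $q$ factor as
\[
(C_\bn,M^C)\to(D_\bn,M')\to(D_\bn,M)\to(D_\bn,M'')\to(E_\bn,M^E).
\]
The first and the last map induce equivalences on each $\Theta_{\mathbf S}$, by cyclic invariance of the trace and the equivalences $i^*i_!\simeq\id$ and $q_!q^*\simeq\id$. So we have to show that $\tau\Psi(D_\bn,-)$ takes $M'\to M\to M''$ to a cofiber sequence. There is no ambiguity about the nullhomotopy here: $M'$ takes values in the image of $i_!$ and $M''$ takes local values, so $\map(M',M'')\simeq0$.

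We factor this sequence further as
\[
M'\to\cc M\to M\to\ee M\to M''.
\]
The three middle terms form a cofiber sequence. The cofiber of $M'_S\to\cc M_S$ is $\Delta_S$, and $\Psi(D_\bn,\Delta)\simeq0$ by hypothesis. The fiber of $\ee M_S\to M''_S$ is $\ee M_S\cc$. Any composite of two such functors vanishes, so $\Psi(D_\bn,\ee M\cc)\simeq0$ as well. Lemma~\ref{lem:tate} finishes the proof.
\end{proof}

\begin{cor}\label{cor:stable}
If $D$ has level $\le l$ and $l+m<p$, then $\Phi^p_m(D)\to\Phi^p(D)$ is an equivalence.
\end{cor}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $m\ge1$. By Proposition~\ref{prop:level}(1) and the inductive hypothesis, $\Phi^p_{m-1}(ND)\simeq\Phi^p(ND)$. Thus $\Phi^p_m(D)\simeq\Phi^p(TD)/\Phi^p(ND)$. Since $p\ge l+2$, Propositions~\ref{prop:level}(2) and~\ref{prop:defect} show that $\Phi^p$ is exact on $ND\to TD\to D$.
\end{proof}

\section{\texorpdfstring{A counterexample of size $\aleph_\omega$}{A counterexample of size Aleph-omega}}\label{sec:example}

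We first exhibit the obstruction for cubes and then transfer it to single categories. For a finite poset $Y$, let $B(Y)$ be the cube $S\mapsto\Fun(Y^S,\Spt^\omega)$, with transition functors given by precomposition with projections. Put $B=B(\partial\Delta^1)$ and $B'=B(\Delta^1)$. Restriction gives a map $B'\to B$. The prime $p$ stays fixed until the proof of Theorem~\ref{thm:negative}.

\begin{lem}\label{lem:mu}
The cube $B$ has level $0$. There are $C_p$-equivariant maps $\mu:\Psi(B)\to\Fp$, one for each $n$, such that
\begin{enumerate}
\item the map $\tau(\mu):\Phi^p(B)\to\tau(\Fp)$ has a section;
\item the composites $\Psi(B')\to\Psi(B)\to\Fp$ are equivariantly null.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\Ind(B(Y)_S)\simeq\Fun(Y^S,\Spt)$. The functors $f_!$ add variables, and the functors $f^*$ take the limit over the omitted variables. Such operations in disjoint sets of variables commute. Hence $B(Y)$ has level $0$, and for $\mathbf S\in X$ with $R=\bigcap_tS_t$ we have $M_{S_1}\circ\dots\circ M_{S_p}\simeq M_R$, compatibly with the counit maps to the identity. So $\Theta_{\mathbf S}(B(Y))\to\Theta_\top(B(Y))$ is identified with $\tr(M_R)\to\tr(\id)$.

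For $B$, bimodules are matrices of spectra indexed by the set $\{0,1\}^\bn$. The entry of $M_R$ at $(y,y')$ is $\sph$ if $y|_R=y'|_R$ and zero otherwise, and the counit is an equivalence on the diagonal. So all maps $\Theta_{\mathbf S}(B)\to\Theta_\top(B)$ are equivalences, and
\[
\Psi(B)\simeq C_*(X;\Fp)\otimes V,\qquad V=\Fp\otimes\Theta_\top(B).
\]
Here $V$ is the vector space of functions $\{0,1\}^\bn\to\Fp$. The action on $V$ is trivial, because each factor $\Spt^\omega$ of $B_\bn$ contributes an invariant line, and $C_p$ can only act trivially on a line over $\Fp$. Define
\[
\mu_0:V\to\Fp,\qquad \mu_0(v)=\sum_{y\in\{0,1\}^\bn}(-1)^{y_0+\dots+y_{n-1}}v(y),
\]
and let $\mu$ be the tensor product of $\mu_0$ with the augmentation $C_*(X;\Fp)\to\Fp$. The map $\mu_0$ has a section. The fiber of the augmentation is $(n-1)$-connective, so $\tau$ inverts the augmentation. This proves (1).

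For $B'$, the transition functors are fully faithful because $\Delta^1$ is weakly contractible. So $\tr(M_R)\simeq\tr(f^*f_!)\simeq\THH(B'_R)$, and the map to $\tr(\id)$ is $\THH(f)$. By additivity, $\THH(B'_R)\simeq\THH(B_R)$ is a finite sum of copies of $\sph$. It follows that $\Psi(B')$ is connective, and that $\pi_0\Psi(B')$ is generated by the images of the groups $\pi_0(\Fp\otimes\THH(B'_R))$ with $R\ne\bn$. Such a group maps to the functions in $V$ which only depend on the coordinates in $R$, and $\mu_0$ vanishes on these. Thus the composite in (2) is zero on $\pi_0$. Its source is connective and its target is discrete, so it is equivariantly null.
\end{proof}

From now on, let $\Lambda=\coprod_{a\ge0}\omega_a$, a set of cardinality $\aleph_\omega$. Put $\sA=\sA_\Lambda(\partial\Delta^1)$ and $\sA'=\sA_\Lambda(\Delta^1)$, and write $r=r_\Lambda:\sA'\to\sA$.

For $S\subset\bn$, let $W_S=\prod_{a\in S}\omega_a$. We view an element $\alpha\in W_S$ as an injection $S\to\Lambda$. A category $\sC\in\Catp$ gives a cube $\Pi\sC$ with
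\[
(\Pi\sC)_S=\prod_{W_S}\sC,
\]
whose transition functors are induced by the projections between the sets $W_S$. The functor $\Pi:\Catp\to\Cub$ preserves Karoubi sequences.

We need the following form of Kuratowski's theorem \cite{Kur}.

\begin{lem}\label{lem:free}
Suppose given a finite subset $F(\alpha')\subset\Lambda$ for every $a\in\bn$ and every $\alpha'\in W_{\bn\setminus\{a\}}$. Then there is an $\alpha\in W_\bn$ such that $\alpha_a\notin F(\alpha|_{\bn\setminus\{a\}})$ for all $a\in\bn$.
\end{lem}
\begin{proof}
We choose the coordinates in decreasing order. Suppose that $\alpha_b$ has been chosen for all $b>a$. There are fewer than $\aleph_a$ possible values of $(\alpha_0,\dots,\alpha_{a-1})$, so the union of the corresponding sets $F(\alpha|_{\bn\setminus\{a\}})$ has cardinality less than $\aleph_a$. Choose $\alpha_a\in\omega_a$ outside this union.
\end{proof}

\begin{prop}\label{prop:transfer}
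There are a map of cubes $\iota:B\to\Pi\sA$ and $C_p$-equivariant maps $\nu:\Psi(\Pi\sA)\to\Fp$, one for each $n$, such that $\nu\circ\Psi(\iota)\simeq\mu$ and $\nu\circ\Psi(\Pi r)\simeq0$.
\end{prop}
\begin{proof}
Fix $n$, and let $Y$ be $\Delta^1$ or $\partial\Delta^1$. Let $\mathfrak F$ be the set of functions $F$ which assign to every $S\subset\bn$ and $\alpha\in W_S$ a finite subset $F(\alpha)\subset\Lambda$ containing the image of $\alpha$, in such a way that $F(\alpha|_R)\subset F(\alpha)$ for $R\subset S$. This set is directed under pointwise inclusion, and every assignment of finite sets is contained in one belonging to $\mathfrak F$. Since products distribute over filtered colimits in $\Catp$, we have
\begin{equation}\label{eq:distribute}
(\Pi\sA_\Lambda(Y))_S\simeq\colim_{F\in\mathfrak F}\ \Fun\Big(\coprod_{\alpha\in W_S}Y^{F(\alpha)},\Spt^\omega\Big),
\end{equation}
naturally in $S$ and $Y$.

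Let $U_F\subset W_\bn$ be the set of all $\alpha$ satisfying the conclusion of Lemma~\ref{lem:free} for $F$. It is nonempty and shrinks as $F$ grows. By monotonicity of $F$,
\begin{equation}\label{eq:free}
\alpha_a\notin F(\alpha|_S)\quad\text{whenever }\alpha\in U_F\text{ and }a\notin S.
\end{equation}
Consider the maps of posets
\[
U_F\times Y^S\longrightarrow\coprod_{\alpha\in W_S}Y^{F(\alpha)}\longrightarrow Y^S.
\]
The first sends $(\alpha,y)$ to the function on $F(\alpha|_S)$ whose value at $\alpha_a$ is $y_a$ for $a\in S$ and whose other values are $0$. The second is restriction along $\alpha:S\to F(\alpha)$. Their composite is the projection. Both are compatible with enlarging $F$ and with the inclusion $\partial\Delta^1\subset\Delta^1$. Both are also compatible with the projections associated with $S\subset S'$. For the first map this is exactly \eqref{eq:free}: the extra points $\alpha_a$ with $a\in S'\setminus S$ do not belong to $F(\alpha|_S)$.

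For a cube or an $\Fp$-module $V$, write $V^\sharp=\colim_{F\in\mathfrak F}\prod_{U_F}V$. Applying $\Fun(-,\Spt^\omega)$ to the maps above and using \eqref{eq:distribute}, we obtain maps of cubes
\[
B(Y)\xrightarrow{\iota}\Pi\sA_\Lambda(Y)\xrightarrow{\rho}B(Y)^\sharp
\]
whose composite is the diagonal. They commute with restriction from $\Delta^1$ to $\partial\Delta^1$.

As $\Psi$ preserves filtered colimits, there is a natural map $\Psi(D^\sharp)\to\Psi(D)^\sharp$ compatible with the diagonals. As all $U_F$ are nonempty, the diagonal $\Fp\to\Fp^\sharp$ is an injective map of vector spaces with trivial action. Choose a retraction of it, and let $\nu$ be the composite
\[
\Psi(\Pi\sA)\xrightarrow{\Psi(\rho)}\Psi(B^\sharp)\to\Psi(B)^\sharp\xrightarrow{\mu^\sharp}\Fp^\sharp\to\Fp .
\]
Then $\nu\circ\Psi(\iota)\simeq\mu$. By naturality, $\nu\circ\Psi(\Pi r)$ factors through $\Psi(B')^\sharp\to\Psi(B)^\sharp\to\Fp^\sharp$, which is null by Lemma~\ref{lem:mu}(2).
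\end{proof}

We can now prove the remaining results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
For an index set of cardinality less than $\aleph_\omega$, apply Theorem~\ref{thm:positive}. An index set $\Lambda'$ of cardinality at least $\aleph_\omega$ contains a copy of $\Lambda=\coprod_a\omega_a$, and setting the other coordinates equal to $0$ exhibits $r$ as a retract of $r_{\Lambda'}$. So it suffices to find a localizing invariant which does not invert $r$.

Let $\Phi=\prod_p\Phi^p$, the product over all primes. Then $\Phi_m\simeq\prod_p\Phi^p_m$. By Propositions~\ref{prop:defect} and~\ref{prop:tower},
\[
E=\Phi_\infty\circ\Pi:\Catp\to\Pro(\Spt)
\]
is a localizing invariant. Suppose that $E(r)$ is an equivalence. Then the canonical map from $E(\sA)$ to the constant pro-spectrum $\Phi(\Pi\sA)$ factors through $\Phi(\Pi r)$. This means that for some $m$, the map $\Phi_m(\Pi\sA)\to\Phi(\Pi\sA)$ factors through $\Phi(\Pi r):\Phi(\Pi\sA')\to\Phi(\Pi\sA)$. Passing to a factor of the product, the same holds for $\Phi^p$ in place of $\Phi$, with the same $m$, for every $p$.

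Choose a prime $p>m$ and consider the commutative diagram
\[
\begin{tikzcd}
\Phi^p_m(B)\ar[r,"\iota"]\ar[d]&\Phi^p_m(\Pi\sA)\ar[d]&\\
\Phi^p(B)\ar[r,"\iota"]&\Phi^p(\Pi\sA)\ar[r,"\tau(\nu)"]&\tau(\Fp).
\end{tikzcd}
\]
Since $\nu\circ\Psi(\Pi r)\simeq0$, the composite $\Phi^p_m(B)\to\tau(\Fp)$ is null. But $B$ has level $0$, so the left vertical map is an equivalence by Corollary~\ref{cor:stable}. The bottom composite is $\tau(\mu)$, which has a section by Lemma~\ref{lem:mu}(1). Hence $\tau(\Fp)\simeq0$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\kappa=\aleph_n$, and let $E$ be a $\kappa$-finitary localizing invariant. By \ref{R2}, every motivic equivalence is an $\aleph_{n+1}$-filtered colimit of motivic equivalences between categories of size at most $\aleph_n$. So $E$ inverts all motivic equivalences by Theorem~\ref{thm:positive}. By \ref{R1}, restriction along $\gamma$ is fully faithful and $E$ descends to an exact functor on $\Mot$. This functor is $\kappa$-finitary by \ref{R2}. Thus (1) implies (2), and it is clear that (2) implies (3).

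Since $\aleph_\omega$ is singular, a regular cardinal $\kappa$ which violates (1) is larger than $\aleph_\omega$. The categories $\sA'$ and $\sA$ have size $\aleph_\omega$, so they are $\kappa$-compact. By Theorem~\ref{thm:negative} and Lemma~\ref{lem:accessible}, some $\kappa$-finitary localizing invariant with values in spectra does not invert the motivic equivalence $r$. Thus (3) implies (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sums}]
Let $\sZ_n=\cone(r_{\omega_n})$. By Theorem~\ref{thm:negative} and Lemma~\ref{lem:cone}, each $\sZ_n$ is acyclic, while $\colim_n\sZ_n\simeq\cone(r_{\omega_\omega})$ is not. By case $(\mathrm C_0)$ of Proposition~\ref{prop:colimits}, the sum $\bigoplus_n\sZ_n$ cannot be acyclic.
\end{proof}

\end{document}
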